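\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\underline{\operatorname{Hom}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sCM}{\underline{\mathrm{CM}}}
\newcommand{\dimv}{\underline{\dim}\,}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title[Extensions on rational double points]{Extensions on rational double points and tensor product multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

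\begin{abstract}
Green and Klein showed that Littlewood--Richardson coefficients govern the extensions of finite length modules over a discrete valuation ring. We solve the corresponding problem for Cohen--Macaulay modules over a rational double point, of any Dynkin type and in any characteristic. The extensions with three prescribed terms form an equidimensional variety, and its number of components is a tensor product multiplicity for the complex Lie algebra of the same type. As an application, we find the generation time of every object of the singularity category. This determines the Orlov spectra of the simple singularities of types $D$ and $E$. Type $A$ is due to Ballard, Favero and Katzarkov.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{The extension problem}
A finite length module over a discrete valuation ring is determined by a partition, called its type. The triples of types which fit into a short exact sequence were found by Green and Klein.

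\begin{Theorem}[{\cite{Kl}, \cite[II.4]{Mac}}]
A module of type $\nu$ has a submodule of type $\lambda$ with quotient of type $\mu$ if and only if the Littlewood--Richardson coefficient $c_{\lambda\mu}^\nu$ is nonzero.
\end{Theorem}

This theorem links extensions of modules to Horn's inequalities; see \cite{F}. For the ring $k[[t]]$, Kn\"orrer periodicity \cite{Kn} turns it into a statement about the surface singularities $xy=t^{n+1}$ of type $A_n$. We will answer the same question for the remaining Dynkin types.

Let $k$ be an algebraically closed field of any characteristic and let $R$ be the complete local ring of a rational double point over $k$. By a \textbf{CM module} we mean a maximal Cohen--Macaulay $R$-module. The dual graph of the minimal resolution is a Dynkin diagram of type $A$, $D$ or $E$. Let $I$ be its set of vertices, numbered as in Bourbaki. By Artin--Verdier \cite{AV}, the indecomposable non-free CM modules $M_i$ are indexed by $i\in I$.

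Let $\g$ be the complex simple Lie algebra with this diagram. For a dominant weight $\lambda=\sum\lambda_i\omega_i$, let $V_\lambda$ be the irreducible representation and put
\begin{equation*}
M_\lambda:=\bigoplus_{i\in I}M_i^{\oplus\lambda_i}.
\end{equation*}
Every CM module is isomorphic to $M_\lambda\oplus R^a$ for unique $\lambda$ and $a$. We call $\lambda$ its \textbf{type}. So a CM module is determined by its type and its rank.

An extension of CM modules is CM. Hence the finite-dimensional vector space $\Ext^1_R(M_\mu,M_\lambda)$ is the disjoint union of the \textbf{strata}
\begin{equation*}
E_{\lambda\mu}^\nu:=\{\,[0\to M_\lambda\to X\to M_\mu\to0] : X\text{ has type }\nu\,\}.
\end{equation*}
The extension problem is to decide which strata are nonempty.

\subsection{Orlov spectra} \label{se:orlov}
In a triangulated category, say that $Y$ is \textbf{built from} $X_1,\dots,X_m$ if there are objects $0=Y_0,Y_1,\dots,Y_m=Y$ and distinguished triangles $Y_{a-1}\to Y_a\to X_a\to Y_{a-1}[1]$. Let $\langle X\rangle$ consist of the direct summands of finite direct sums of shifts of $X$. The \textbf{generation time} of $X$ is the least $t$ such that every object is a direct summand of one built from $t+1$ objects of $\langle X\rangle$. (One gets the same number if summands may be taken at each stage \cite[\S2.2]{BV}.) The set of finite generation times is the \textbf{Orlov spectrum} of the category \cite{O}.

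The Orlov spectrum of a hypersurface singularity is that of its stable category of maximal Cohen--Macaulay modules. For $R$ we denote this category by $\sCM(R)$. Ballard, Favero and Katzarkov gave an upper bound for isolated hypersurface singularities, and they computed the spectrum in type $A$.

\begin{Theorem}[\cite{BFK}]
The Orlov spectrum of $\C[t]/(t^{n+1})$ is $\{\lfloor d/p\rfloor : p=1,2,\dots\}$, where $d=\lfloor (n-1)/2\rfloor$.
\end{Theorem}

\subsection{Statement of the main results}
From now on $c_{\lambda\mu}^\nu$ is the multiplicity of $V_\nu$ in $V_\lambda\otimes V_\mu$. The invariant form on weights is normalized so that roots have squared length $2$.

\begin{Theorem} \label{th:main}
The stratum $E_{\lambda\mu}^\nu$ is locally closed and has exactly $c_{\lambda\mu}^\nu$ irreducible components. Each of them has dimension $\frac12\big(|\lambda+\mu|^2-|\nu|^2\big)$.
\end{Theorem}

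For example, take type $D_4$ and $\lambda=\mu=\omega_2$. The tensor square of the adjoint representation is multiplicity free, with highest weights
\begin{equation*}
2\omega_2,\quad \omega_1+\omega_3+\omega_4,\quad 2\omega_1,\quad 2\omega_3,\quad 2\omega_4,\quad \omega_2,\quad 0.
\end{equation*}
So $\Ext^1_R(M_2,M_2)$ has seven strata, all irreducible, of dimensions $0,1,2,2,2,3,4$.

\begin{Corollary} \label{th:filt}
Let $X,X_1,\dots,X_m$ be CM modules of types $\nu,\lambda^1,\dots,\lambda^m$. Then $X$ is built from $X_1,\dots,X_m$ in $\sCM(R)$ if and only if $V_\nu$ occurs in $V_{\lambda^1}\otimes\dots\otimes V_{\lambda^m}$. The module $X$ has a filtration with successive quotients $X_1,\dots,X_m$ if and only if this condition holds and the rank of $X$ is the sum of the ranks of the $X_a$.
\end{Corollary}

Thus every theorem on the constituents of tensor products applies to extensions. For instance, let $X,Y,Z$ have types $\nu,\lambda,\mu$ with $\lambda+\mu-\nu$ in the root lattice, and suppose that $X^{\oplus N}$ is an extension of $Z^{\oplus N}$ by $Y^{\oplus N}$ for some $N\ge1$. In types $A$ and $D$, the saturation theorems of \cite{KT} and \cite{OAI} imply that $X$ is an extension of $Z$ by $Y$. In type $E$ this implication is equivalent to the saturation conjecture of Kapovich--Millson \cite{KM}, which we do not prove.

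We use Corollary \ref{th:filt} to compute all generation times. Define $i^*$ by $\omega_{i^*}=-w_0\omega_i$. If $X$ has type $\lambda$, let $J(X):=\{i:\lambda_i\ne0\text{ or }\lambda_{i^*}\ne0\}$.

\begin{Theorem} \label{th:time}
Let $X$ be a non-free CM module and $J=J(X)$. If $J=I$, then $X$ has generation time $0$ in $\sCM(R)$. Otherwise its generation time is as follows.
\begin{enumerate}
\item In type $A_n$ it is $\max\big(1,\lfloor (n-1)/(2p)\rfloor\big)$, where $p$ is the largest element of $J$ with $2p\le n+1$.
\item In type $D_n$ it is $\lfloor (n-2)/p\rfloor$ if $p=\max J\le n-2$. It is $2$ if $J=\{n-1\}$ or $J=\{n\}$, and it is $1$ in all other cases.
\item In type $E$ it is $2$ for $J=\{1\}$ and $J=\{7\}$ in $E_7$ and for $J=\{8\}$ in $E_8$. It is $1$ in all other cases.
\end{enumerate}
\end{Theorem}

\begin{Corollary} \label{th:spec}
The Orlov spectrum of a rational double point is $\{\lfloor d/p\rfloor : p=1,2,\dots\}$, where $d$ is given by the table
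\begin{equation*}
\begin{array}{c|ccccc}
 & A_n & D_n & E_6 & E_7 & E_8\\ \hline
d & \lfloor (n-1)/2\rfloor & n-2 & 1 & 2 & 2
\end{array}
\end{equation*}
If $k$ does not have characteristic $2$, the same holds for simple hypersurface singularities of every positive dimension.
\end{Corollary}

Let us describe the relation to earlier work. The labelling of CM modules by dominant weights is the one given by first Chern classes, and Ishii \cite{Is} used it to describe their deformations. Our proof passes to modules over the stable endomorphism algebra $\Pi$ of $\bigoplus M_i$. When $k=\C$, the McKay correspondence \cite{Au} identifies $\Pi$ with the preprojective algebra. In that case the results of section \ref{se:modules} are due to Lusztig \cite{L} and Kashiwara--Saito \cite{KS}, and the varieties in section \ref{se:strata} are closely related to the multiplicity varieties of Malkin \cite{M} and Nakajima \cite{N}. In small characteristic, one diagram can belong to several rational double points, and these need not be quotient singularities. So we run the arguments of \cite{L,KS} using only almost split sequences. What we add is the identification of these varieties with strata of extensions, the uniformity in $R$, and the computation of generation times in types $D$ and $E$.

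\section{Background}

Let $\alpha_i$ be the simple roots, let $Q_+$ be the monoid they generate, and let $W$ be the Weyl group. We write $j\sim i$ for adjacent vertices, so that $\alpha_i=2\omega_i-\sum_{j\sim i}\omega_j$. The $k$-linear dual is denoted $D$.

\subsection{Almost split sequences}
The ring $R$ is a Gorenstein isolated singularity. So $\Ext^1_R(X,R)=0$ for every CM module $X$, and $\sCM(R)$ is a triangulated Krull--Schmidt category with finite-dimensional morphism spaces $\sHom(X,Y)$. We have $\sHom(X,Y[1])=\Ext^1_R(X,Y)$, and the distinguished triangles come from short exact sequences.

We need two further facts. The first is the description of the Auslander--Reiten quiver in arbitrary characteristic \cite{AR}. The second is Auslander--Reiten duality \cite[Ch.~3]{Y}, combined with the first.

\begin{Theorem} \label{th:AR}
Let $i\in I$.
\begin{enumerate}
\item For some $a_i\ge 0$ there is an almost split sequence
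\begin{equation*}
0\to M_i\to R^{a_i}\oplus\bigoplus_{j\sim i}M_j\to M_i\to0.
\end{equation*}
\item There is an isomorphism $\Ext^1_R(X,M_i)\cong D\sHom(M_i,X)$, natural in the CM module $X$.
\end{enumerate}
\end{Theorem}

Put $M=\bigoplus_{i}M_i$ and $\Pi=\sHom(M,M)$. This is a basic finite-dimensional algebra with primitive idempotents $e_i$. All $\Pi$-modules will be finite-dimensional right modules. Let $S_i$ be the simple modules. The projective cover of $S_i$ is $P_i=e_i\Pi=\sHom(M,M_i)$. By Theorem \ref{th:AR}(2), its injective hull is $Q_i=D(\Pi e_i)\cong\Ext^1_R(M,M_i)$. Put $P_\mu=\bigoplus P_i^{\oplus\mu_i}$ and $Q_\lambda=\bigoplus Q_i^{\oplus\lambda_i}$.

For a $\Pi$-module $T$, let $T_i=Te_i$ and define
\begin{equation*}
\dimv T=\sum_i(\dim T_i)\,\alpha_i,\qquad t_i(T)=\dim\Hom_\Pi(T,S_i),\qquad s_i(T)=\dim\Hom_\Pi(S_i,T).
\end{equation*}
Then $T$ is a quotient of $P_\mu$ exactly when $t_i(T)\le\mu_i$ for all $i$. It embeds in $Q_\lambda$ exactly when $s_i(T)\le\lambda_i$ for all $i$.

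\subsection{The crystal $B(\infty)$}
Kashiwara's crystal $B(\infty)$ has lowering operators $f_i$, and their conjugates $f_i^*$ under the Kashiwara involution. The corresponding string lengths are $\varepsilon_i$ and $\varepsilon_i^*$. The tensor product rule for crystals can be stated as follows.

\begin{Theorem}[{\cite[\S4, \S8]{Ka}}] \label{th:rule}
The multiplicity $c_{\lambda\mu}^\nu$ is the number of $b\in B(\infty)$ of weight $\nu-\lambda-\mu$ such that $\varepsilon_i(b)\le\mu_i$ and $\varepsilon_i^*(b)\le\lambda_i$ for all $i$.
\end{Theorem}

We will recognize $B(\infty)$ by a criterion of Kashiwara--Saito, in the form given by Tingley--Webster. Let $B$ be a set with a map $\wt:B\to-Q_+$ and a unique element $b_0$ of weight $0$. Let $f_i,f_i^*:B\to B$ be injective maps which lower the weight by $\alpha_i$. Let $\varepsilon_i(b)$ be the largest $c$ with $b\in f_i^c(B)$, and define $\varepsilon_i^*$ in the same way. Assume that for each $b\ne b_0$, some $\varepsilon_i(b)$ and some $\varepsilon_j^*(b)$ are positive. Put
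\begin{equation*}
\kappa_i(b)=\varepsilon_i(b)+\varepsilon_i^*(b)+(\wt b,\alpha_i).
\end{equation*}

\begin{Theorem}[{\cite[Prop.~3.2.3]{KS}, \cite[Prop.~1.4]{TW}}] \label{th:crit}
Suppose that for all $b\in B$ and $i\in I$ we have $\kappa_i(b)\ge0$, and that
\begin{enumerate}
\item $f_i^*f_jb=f_jf_i^*b$ for $j\ne i$;
\item if $\kappa_i(b)=0$, then $f_ib=f_i^*b$;
\item if $\kappa_i(b)\ge1$, then $\varepsilon_i^*(f_ib)=\varepsilon_i^*(b)$ and $\varepsilon_i(f_i^*b)=\varepsilon_i(b)$;
\item if $\kappa_i(b)\ge2$, then $f_if_i^*b=f_i^*f_ib$.
\end{enumerate}
Then there is a bijection $B\to B(\infty)$ which respects $\wt$, the $f_i$ and the $f_i^*$.
\end{Theorem}

\subsection{Sums of adjoint orbits}
Let $G$ be the simply connected group with Lie algebra $\g$. Using the invariant form, we regard weights as elements of a Cartan subalgebra. Choose a maximal compact subgroup $K$ so that real weights lie in $\sqrt{-1}\operatorname{Lie}K$. The following is the standard description of a moment polytope.

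\begin{Theorem}[see \cite{BS}] \label{th:moment}
Let $\lambda^1,\dots,\lambda^m$ be dominant weights. The dominant real weights in $K\lambda^1+\dots+K\lambda^m$ form a rational convex polytope. A dominant rational weight $\nu$ lies in it if and only if $V_{N\nu}$ occurs in $V_{N\lambda^1}\otimes\dots\otimes V_{N\lambda^m}$ for some $N\ge1$.
\end{Theorem}

An element of $\g$ is \textbf{regular} if its centralizer has dimension $|I|$. This condition is Zariski open. A dominant weight is regular exactly when all its coordinates $\lambda_i$ are positive. If $x_\alpha$ denotes a root vector for $\alpha$, then $\sum_{i}x_{\alpha_i}$ is regular.

\section{Proof of the main result}

\subsection{From extensions to homomorphisms}
An extension $\xi\in\Ext^1_R(M_\mu,M_\lambda)$ has a connecting homomorphism
\begin{equation*}
\delta_\xi:P_\mu=\sHom(M,M_\mu)\longrightarrow\Ext^1_R(M,M_\lambda)=Q_\lambda.
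\end{equation*}
By Yoneda's lemma, $\xi\mapsto\delta_\xi$ is a linear isomorphism onto $\Hom_\Pi(P_\mu,Q_\lambda)$.

\begin{Lemma} \label{th:type}
The middle term of $\xi$ has type $\lambda+\mu-\dimv(\im\delta_\xi)$.
\end{Lemma}

\begin{proof}
Let $N=R\oplus M$ and $A=\End_R(N)$, so that $\Pi$ is a quotient of $A$. The functor $\Hom_R(N,-)$ is an equivalence from CM modules to finitely generated projective $A$-modules. Hence we may speak of the type of such a projective. If an $A$-module $T$ has a finite resolution by them, let $\chi(T)$ be the alternating sum of the types of the terms. This weight does not depend on the resolution and is additive in short exact sequences.

If $X$ is the middle term of $\xi$ and has type $\nu$, we have the resolution
\begin{equation*}
0\to\Hom_R(N,M_\lambda)\to\Hom_R(N,X)\to\Hom_R(N,M_\mu)\to\im\delta_\xi\to0.
\end{equation*}
So $\chi(\im\delta_\xi)=\lambda+\mu-\nu$. For the almost split sequence ending in $M_i$, the image of the connecting homomorphism is $S_i$. Thus $\chi(S_i)=2\omega_i-\sum_{j\sim i}\omega_j=\alpha_i$. By additivity, $\chi(T)=\dimv T$ for every $\Pi$-module $T$.
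\end{proof}

In particular, $E_{\lambda\mu}^\nu$ is defined by prescribing the ranks of the linear maps $P_\mu e_i\to Q_\lambda e_i$, and so it is locally closed.

The next lemma is all that we need to know about the relations of $\Pi$.

\begin{Lemma} \label{th:ext}
For every $\Pi$-module $T$,
\begin{equation*}
\dim\Ext^1_\Pi(S_i,T)=\dim\Ext^1_\Pi(T,S_i)=t_i(T)+s_i(T)-(\dimv T,\alpha_i).
\end{equation*}
In particular, $\Ext^1_\Pi(S_i,S_i)=0$.
\end{Lemma}

\begin{proof}
The almost split sequence gives a triangle $M_i\xrightarrow{a}\bigoplus_{j\sim i}M_j\xrightarrow{b}M_i\to M_i[1]$. Applying $\sHom(M,-)$ and $\sHom(-,M)$, we get exact sequences
\begin{gather*}
e_i\Pi\xrightarrow{a\cdot}\bigoplus_{j\sim i}e_j\Pi\xrightarrow{b\cdot}e_i\Pi\to S_i\to0,\\
\Pi e_i\xrightarrow{\cdot b}\bigoplus_{j\sim i}\Pi e_j\xrightarrow{\cdot a}\Pi e_i\to DS_i\to0.
\end{gather*}
The cokernels are simple because $b$ is right almost split and $a$ is left almost split. Apply $\Hom_\Pi(-,T)$ to the projective terms of the first sequence, and $T\otimes_\Pi-$ to those of the second. Both give the complex
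\begin{equation*}
T_i\xrightarrow{\cdot b}\bigoplus_{j\sim i}T_j\xrightarrow{\cdot a}T_i.
\end{equation*}
By the first description, its left and middle homology groups are $\Hom_\Pi(S_i,T)$ and $\Ext^1_\Pi(S_i,T)$. By the second, its middle and right homology groups are $D\Ext^1_\Pi(T,S_i)$ and $D\Hom_\Pi(T,S_i)$. Its Euler characteristic is $(\dimv T,\alpha_i)$, and the formula follows.
\end{proof}

\subsection{The components of the module varieties} \label{se:modules}
For $v=\sum v_i\alpha_i\in Q_+$, let $\Lambda(v)$ be the reduced variety of $\Pi$-module structures on $k^v:=\bigoplus k^{v_i}$ in which $e_i$ acts as the $i$th projection. The connected group $G_v=\prod GL_{v_i}(k)$ acts on it, and the orbits are the isomorphism classes. Let $B$ be the set of irreducible components of all the $\Lambda(v)$. For a component $Z$ of $\Lambda(v)$, put $\wt Z=-v$, and let $\varepsilon_i(Z)$ and $\varepsilon_i^*(Z)$ be the generic values of $t_i$ and $s_i$ on $Z$. By semicontinuity these are also the minimum values.

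For a module $T$, let $r_iT$ be the intersection of the kernels of all maps $T\to S_i$. Let $\soc_iT$ be the sum of the images of all maps $S_i\to T$, and let $r_i^*T=T/\soc_iT$. Since $S_i$ has no self-extensions, $t_i(r_iT)=0$ and $s_i(r_i^*T)=0$.

\begin{Proposition} \label{th:strings}
The variety $\Lambda(v)$ is equidimensional of dimension
\begin{equation*}
d(v)=\sum_i v_i^2-\tfrac12(v,v).
\end{equation*}
For each $i$ and $0\le c\le v_i$, there is a bijection $Z\mapsto r_iZ$ from the components of $\Lambda(v)$ with $\varepsilon_i=c$ to the components of $\Lambda(v-c\alpha_i)$ with $\varepsilon_i=0$. If $U$ is a dense open subset of $r_iZ$, then for general $T\in Z$ the module $r_iT$ is isomorphic to a point of $U$.

The same statements hold for $r_i^*$ and $\varepsilon_i^*$.
\end{Proposition}

\begin{proof}
Let $\Lambda(v)_{i,c}$ be the locally closed subset where $t_i=c$, and put $v'=v-c\alpha_i$. Let $F\subset\Lambda(v)$ consist of the structures for which the coordinate subspace $k^{v'}$ is a submodule $T'$ with $t_i(T')=0$. For $T\in F$ the quotient $T/T'$ is $S_i^{\oplus c}$, and $T'=r_iT$.

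The fibre $F_{T'}$ of $F\to\Lambda(v')_{i,0}$ is the vector space of cocycles. It is cut out by linear equations which depend algebraically on $T'$, and it fits into the exact sequence
\begin{equation*}
0\to\Hom_\Pi(S_i^{\oplus c},T')\to\Hom_k(k^c,T'_i)\to F_{T'}\to\Ext^1_\Pi(S_i^{\oplus c},T')\to0.
\end{equation*}
By Lemma \ref{th:ext}, its dimension is $c\,(v_i'-(v',\alpha_i))$, which does not depend on $T'$. So $F$ is a vector bundle over the open subset $\Lambda(v')_{i,0}$ of $\Lambda(v')$.

Let $H\subset G_v$ be the stabilizer of $k^{v'}$. It is connected and has codimension $cv_i'$. The action map $G_v\times_HF\to\Lambda(v)_{i,c}$ is a bijective morphism. Also
\begin{equation*}
cv_i'+c\,(v_i'-(v',\alpha_i))=d(v)-d(v').
\end{equation*}
Now argue by induction on $\sum v_i$, the case $v=0$ being trivial. For $c>0$, the above shows that $\Lambda(v)_{i,c}$ is empty or equidimensional of dimension $d(v)$, and that its components correspond to those of $\Lambda(v')_{i,0}$. Every nonzero module has a simple quotient, so these finitely many sets cover $\Lambda(v)$. Hence $\Lambda(v)$ is equidimensional of dimension $d(v)$, and its components with $\varepsilon_i=c$ are the closures of the components of $\Lambda(v)_{i,c}$. This gives the bijection, and the assertion about $U$ follows from its construction. For $c=0$ the bijection is the identity.

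Lemma \ref{th:ext} is symmetric under duality, so the same argument applied to $\Pi^{\mathrm{op}}$ proves the starred statements.
\end{proof}

Define $f_iZ$ to be the unique component with $r_if_iZ=r_iZ$ and $\varepsilon_i(f_iZ)=\varepsilon_i(Z)+1$. Define $f_i^*$ similarly. These maps are injective and lower the weight by $\alpha_i$. Their string lengths are $\varepsilon_i$ and $\varepsilon_i^*$.

\begin{Proposition} \label{th:crystal}
There is a bijection $B\to B(\infty)$ which preserves $\wt$, the $\varepsilon_i$ and the $\varepsilon_i^*$.
\end{Proposition}

\begin{proof}
We check the hypotheses of Theorem \ref{th:crit}. A nonzero module has a simple quotient and a simple submodule, so the assumption preceding that theorem holds. By Lemma \ref{th:ext}, $\kappa_i(Z)$ is the generic dimension of $\Ext^1_\Pi(S_i,T)$ on $Z$, and so it is nonnegative.

Let $\varepsilon_i(Z')=0$. A general point $T$ of $f_i^cZ'$ is a general extension of $S_i^{\oplus c}$ by a general $T'\in Z'$. In the exact sequence
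\begin{equation*}
0\to\Hom_\Pi(S_i,T')\to\Hom_\Pi(S_i,T)\to k^c\to\Ext^1_\Pi(S_i,T'),
\end{equation*}
the last map is the extension class, so it has maximal rank. Therefore
\begin{equation*}
\varepsilon_i^*(f_i^cZ')=\varepsilon_i^*(Z')+\max(0,c-\kappa_i(Z')),\qquad
\kappa_i(f_i^cZ')=\max(0,\kappa_i(Z')-c).
\end{equation*}
The same holds with starred and unstarred symbols exchanged. So for every $Z\in B$,
\begin{equation} \label{eq:jump}
\varepsilon_i^*(f_iZ)-\varepsilon_i^*(Z)=\varepsilon_i(f_i^*Z)-\varepsilon_i(Z)=
\begin{cases}1&\text{if }\kappa_i(Z)=0,\\0&\text{if }\kappa_i(Z)\ge1,\end{cases}
\end{equation}
and $\kappa_i(f_iZ)\ge\kappa_i(Z)-1$. This proves condition (3).

For any $i,j$, equal or not, and any module $T$, we have
\begin{equation*}
r_jr_i^*T=(r_jT+\soc_iT)/\soc_iT\cong r_jT/(r_jT\cap\soc_iT)=r_i^*r_jT.
\end{equation*}
By Proposition \ref{th:strings}, it follows that $r_jr_i^*Z=r_i^*r_jZ$ for all $Z\in B$. Consequently, this component is unchanged when $Z$ is replaced by $f_jZ$ or by $f_i^*Z$.

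If $j\ne i$, then $Z$ is determined by $r_i^*r_jZ$ and $\wt Z$, since the difference of their weights records both $\varepsilon_j(Z)$ and $\varepsilon_i^*(r_jZ)$. This proves (1).

If $j=i$, then $Z$ is determined by $r_i^*r_iZ$, $\wt Z$ and $\varepsilon_i(Z)$. So to prove (2) and (4), it is enough to compare $\varepsilon_i$ on the two sides. By (\ref{eq:jump}), in each case both sides have $\varepsilon_i$ equal to $\varepsilon_i(Z)+1$.
\end{proof}

\subsection{The components of the strata} \label{se:strata}

\begin{proof}[Proof of Theorem \ref{th:main}]
Put $v=\lambda+\mu-\nu$. By Lemma \ref{th:type}, $E_{\lambda\mu}^\nu$ is the variety of maps $P_\mu\to Q_\lambda$ whose image has dimension vector $v$. If $v\notin Q_+$, it is empty and $c_{\lambda\mu}^\nu=0$. So assume that $v\in Q_+$.

We have $\Hom_\Pi(P_i,T)=T_i$ and $\Hom_\Pi(T,Q_i)=DT_i$. Hence the triples
\begin{equation*}
(T,p,q),\qquad T\in\Lambda(v),\quad p:P_\mu\to T,\quad q:T\to Q_\lambda,
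\end{equation*}
form a trivial vector bundle of rank $(\lambda+\mu,v)$ over $\Lambda(v)$. Let $Y$ be the open subset where $p$ is surjective and $q$ is injective. The components of $Y$ correspond to those components of $\Lambda(v)$ which contain a module with $t_i\le\mu_i$ and $s_i\le\lambda_i$ for all $i$. These are the $Z$ with $\varepsilon_i(Z)\le\mu_i$ and $\varepsilon_i^*(Z)\le\lambda_i$ for all $i$. By Proposition \ref{th:crystal} and Theorem \ref{th:rule}, there are $c_{\lambda\mu}^\nu$ of them. Each component of $Y$ has dimension $d(v)+(\lambda+\mu,v)$.

The morphism $Y\to E_{\lambda\mu}^\nu$, $(T,p,q)\mapsto qp$, is surjective, and each fibre is a single free $G_v$-orbit. Since $G_v$ is connected, each component of $Y$ is a union of fibres. So the closure of its image is irreducible of dimension
\begin{equation*}
d(v)+(\lambda+\mu,v)-\sum_i v_i^2=(\lambda+\mu,v)-\tfrac12(v,v)=\tfrac12\big(|\lambda+\mu|^2-|\nu|^2\big).
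\end{equation*}
These closures cover $E_{\lambda\mu}^\nu$, and so they are its components. If two components of $Y$ give the same closure, then their images share a dense open subset. Their intersection then has full dimension, and they coincide.
\end{proof}

\begin{proof}[Proof of Corollary \ref{th:filt}]
Free summands contribute nothing to $\Ext^1_R$ between CM modules. So by Theorem \ref{th:main}, two CM modules of types $\lambda,\mu$ have an extension of type $\nu$ if and only if $c_{\lambda\mu}^\nu\ne0$. By induction on $m$, the types of the iterated extensions of $X_1,\dots,X_m$ are exactly the highest weights of $V_{\lambda^1}\otimes\dots\otimes V_{\lambda^m}$. Both statements follow, because the type determines an object of $\sCM(R)$, and the type and rank determine a module.
\end{proof}

\section{Generation times}

\subsection{Reduction to regular elements}
The triangle $M_i\to0\to M_i[1]\to M_i[1]$ and Corollary \ref{th:filt} show that $M_i[1]\cong M_{i^*}$. Fix a non-free CM module $X$ and let $J=J(X)$. Then $J=J^*$, and $\langle X\rangle$ consists of the objects whose type is supported on $J$.

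Let $\z$ be the complex span of the $\omega_j$ for $j\in J$, and let $\mathfrak{l}$ be its centralizer in $\g$. Let $\n$ be the sum of the root spaces for the positive roots whose support meets $J$, and let $\n^-$ be the opposite subalgebra. Thus $\g=\n^-\oplus\mathfrak{l}\oplus\n$.

\begin{Proposition} \label{th:reg}
For $m\ge1$, the following are equivalent.
\begin{enumerate}
\item The generation time of $X$ is at most $m-1$.
\item Some sum of $m$ elements of $G\cdot\z$ is regular semisimple.
\item Some sum of $m$ elements of $G\cdot(\z+\n)$ is regular.
\end{enumerate}
\end{Proposition}

\begin{proof}
The objects built from $m$ objects of $\langle X\rangle$ are closed under direct sums. So (1) holds if and only if one of them has every $M_i$ as a summand. By Corollary \ref{th:filt}, this means that some tensor product of $m$ irreducible representations, with highest weights supported on $J$, has a constituent of regular highest weight.

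Let $\Sigma$ be the union of the orbits $K\lambda$, over all dominant weights $\lambda$ supported on $J$. A rational polytope which contains a regular point contains a regular rational point. So by Theorem \ref{th:moment}, (1) holds if and only if some sum of $m$ elements of $\Sigma$ is regular.

Such a sum lies in $\sqrt{-1}\operatorname{Lie}K$ and is semisimple. Thus (1) implies (2), and clearly (2) implies (3). Now $\Sigma$ is Zariski dense in $G\cdot\z$. The latter is dense in $G\cdot(\z+\n)$, because for general $z\in\z$ every element of $z+\n$ is conjugate to $z$. Regularity is an open condition, so (3) implies (1).
\end{proof}

By the description of $\langle X\rangle$, the generation time is $0$ exactly when $J=I$. For the rest of the proof of Theorem \ref{th:time}, assume that $J\ne I$.

\subsection{Upper bounds}
We obtain upper bounds by cutting a regular nilpotent element into pieces. Call a set of pairwise orthogonal roots \textbf{visible} if some $W$-conjugate of a dominant weight supported on $J$ is orthogonal to none of them. Subsets and $W$-conjugates of visible sets are visible. We identify subsets of $I$ with sets of simple roots.

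\begin{Lemma} \label{th:visible}
If $I$ is a disjoint union of $m$ visible sets, then the generation time of $X$ is at most $m-1$.
\end{Lemma}

\begin{proof}
Let $I'\subset I$ be visible, as witnessed by $w\lambda$. The reflections in the roots of $I'$ change the signs of the numbers $(w\lambda,\alpha_i)$, $i\in I'$, independently. So we may assume that all of them are positive. Then $\sum_{i\in I'}x_{\alpha_i}$ is conjugate to an element of $\n$. Adding over the $m$ sets, we see that the regular element $\sum_{i\in I}x_{\alpha_i}$ satisfies Proposition \ref{th:reg}(3).
\end{proof}

\emph{Type $A_n$.} Let $p$ be as in Theorem \ref{th:time}, and suppose that $m\ge2$ and $2pm\ge n$. Divide $I$ into residue classes modulo $m$. A class has $s\le2p$ elements, and its roots involve $s$ disjoint pairs of coordinates, so $2s\le n+1$. The weight $\omega_p+\omega_{n+1-p}$ has coordinates $1,0,-1$ with multiplicities $p$, $n+1-2p$, $p$. Each multiplicity is at most $n+1-s$. Hence, for $1\le j\le s$, its $j$th and $(n+1-s+j)$th coordinates differ. After permuting coordinates, we see that the class is visible. The least admissible $m$ gives the bound in Theorem \ref{th:time}(1).

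\emph{Type $D_n$.} Here $\alpha_i=\epsilon_i-\epsilon_{i+1}$ for $i<n$, and $\alpha_n=\epsilon_{n-1}+\epsilon_n$.

First suppose that $\epsilon_1+\dots+\epsilon_p$ is supported on $J$, for some $p\le n-1$. This weight is $\omega_p$ if $p\le n-2$, and $\omega_{n-1}+\omega_n$ if $p=n-1$. Let $m\ge2$ and $pm\ge n-1$. Divide $\{1,\dots,n-1\}$ into residue classes modulo $m$. Each class $C$ has at most $p$ elements. So our weight has a conjugate whose coordinates are $1$ on $C$, $0$ at $n$, and $0$ or $-1$ elsewhere. This conjugate is positive on $\alpha_i$ for $i\in C$, and also on $\alpha_n$ if $n-1\in C$. Adding $n$ to the class of $n-1$, we get a partition of $I$ into $m$ visible sets. This gives the required bound whenever $J$ contains both or neither of $n-1$ and $n$.

Otherwise $n$ is even, since $J=J^*$, and by symmetry we may assume that $n\in J$. Put $I_1=\{1,3,\dots,n-3\}$ and $I_2=\{2,4,\dots,n-2\}$. The conjugates of $\omega_n$ are the vectors $(\pm\frac12,\dots,\pm\frac12)$ with an even number of minus signs. For each of $I_1$ and $I_2$, give opposite signs to the two coordinates of each root, and use the last coordinate to correct the parity. This shows that $I_1$ and $I_2$ are visible. The vector used for $I_1$ is also non-orthogonal to one of $\alpha_{n-1},\alpha_n$, and we add this root to $I_1$. The other one is visible on its own. So the generation time is at most $2$.

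If $J$ also contains some $p\le n-2$, we use $\omega_p+\omega_n$ instead. It has coordinates $\frac32$ and $\frac12$, and we put one of each in the last two places. Then $I_1\cup\{n-1,n\}$ is visible, and the generation time is $1$.

\emph{Type $E$.} We use Dynkin's classification of subsystems \cite{Dy}, which gives the following facts about sets of pairwise orthogonal roots, taken up to sign.
\begin{itemize}
\item In each of $E_6,E_7,E_8$, all pairs are $W$-conjugate.
\item In $E_6$ and in $E_8$, all triples are conjugate. In $E_7$ there are two classes of triples. One contains $\{2,5,7\}$, and the other contains both $\{1,4,6\}$ and $\{2,3,5\}$.
\item In $E_7$ and in $E_8$, the quadruples whose half sum is not in the root lattice form a single class. It contains every orthogonal quadruple of simple roots.
\end{itemize}
Consider the following roots, written by their coefficients on the simple roots.
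\begin{equation*}
\begin{array}{c|llll}
E_6 & 111110 & 011111 & 111211 & \\
E_7 & 1112211 & 1122111 & 1112110 & 0112221\\
E_8 & 11232211 & 12233211 & 11233221 & 22343210
\end{array}
\end{equation*}
The roots in each row are pairwise orthogonal. In the last two rows, the first coefficients have odd sum. A positive root is non-orthogonal to $\sum_{j\in J}\omega_j$ exactly when its support meets $J$.

Suppose that $J$ is not one of the three exceptional sets in Theorem \ref{th:time}(3). Then $J$ meets the support of every root in the relevant row. (In $E_6$ we use that $J$ contains both or neither of $1$ and $6$.) So the row is visible. By the facts above, the two sets $\{1,4,6,8\}\cap I$ and $\{2,3,5,7\}\cap I$ are visible, and the generation time is $1$.

In each exceptional case, $J$ meets the supports of three of the four roots. So some triple is visible, and hence so is every pair. In $E_8$ we use the partition $\{1,4,7\}$, $\{2,3,5\}$, $\{6,8\}$. In $E_7$ we use either $\{2,5,7\}$, $\{1,4\}$, $\{3,6\}$ or $\{1,4,6\}$, $\{2,3\}$, $\{5,7\}$, according to the class of the visible triple. So the generation time is at most $2$.

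\subsection{Lower bounds}
In type $A_n$, every element of $G\cdot\z$ is a scalar matrix plus a matrix of rank at most $2p$. If a sum of $m$ of them has distinct eigenvalues, then $2pm\ge n$.

In type $D_n$ with $p=\max J\le n-2$, every element of $G\cdot\z$ has rank at most $2p$ on $\C^{2n}$. A regular semisimple element has rank at least $2n-2$. So we need $pm\ge n-1$.

By Proposition \ref{th:reg}(2), our upper bounds are sharp in these cases. The next lemma deals with the rest, and completes the proof of Theorem \ref{th:time}.

\begin{Lemma}
The generation time is at least $2$ for $J=\{n-1\}$ or $\{n\}$ in $D_n$ with $n$ even, for $J=\{1\}$ or $\{7\}$ in $E_7$, and for $J=\{8\}$ in $E_8$.
\end{Lemma}

\begin{proof}
Suppose that it is at most $1$. Then a general sum of two elements of $G\cdot(\z+\n)$ is regular. Since $J=J^*$, the parabolic subalgebras $\mathfrak{l}+\n$ and $\mathfrak{l}+\n^-$ are conjugate, and a general pair of their conjugates is opposite. Hence a general element $A$ of $\z+\n+\n^-$ is regular.

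Let $L'$ be the connected subgroup with Lie algebra $\mathfrak{l}'=[\mathfrak{l},\mathfrak{l}]$. The centralizer of $A$ contains the stabilizer in $\mathfrak{l}'$ of the component of $A$ in $\n\oplus\n^-$. It also contains $A$, which is not in $\mathfrak{l}'$. So if $L'$ has $e$ algebraically independent invariants on $\n\oplus\n^-$, then
\begin{equation} \label{eq:count}
|I|\ \ge\ 1+\dim\mathfrak{l}'-2\dim\n+e.
\end{equation}

In $D_n$ we have $\mathfrak{l}'=\mathfrak{sl}_n$ and $2\dim\n=n(n-1)$. The Killing form gives $e\ge1$, so the right side is at least $n+1$. For $J=\{7\}$ in $E_7$ it is at least $1+78-54$. For $J=\{8\}$ in $E_8$ it is at least $1+133-114$. In all these cases we have a contradiction.

For $J=\{1\}$ in $E_7$ we have $\dim\mathfrak{l}'=2\dim\n=66$, so it suffices to find seven independent invariants. Here $\omega_1$ is the highest root $\theta$. It defines a grading $\g=\bigoplus_{a=-2}^2\g_a$ with $\n=\g_1\oplus\g_2$. The lines $\g_{\pm2}$ are trivial $L'$-modules, which gives two invariants. The map $\ad x_\theta$ identifies the $L'$-modules $\g_{-1}$ and $\g_1$. Define an invariant quartic $h$ on $\g_1$ by $(\ad y)^4x_{-\theta}=h(y)\,x_\theta$.

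The roots $1112211$, $1122111$, $1112110$, $1122210$ occur in $\g_1$, are pairwise orthogonal, and have sum $2\theta$. Call them $\beta_1,\dots,\beta_4$. They give four commuting copies of $\mathfrak{sl}_2$, and $x_{-\theta}$ is a lowest weight vector of weight $-1$ for each. So $h(\sum u_ax_{\beta_a})$ is a nonzero multiple of $u_1u_2u_3u_4$. Every binary quartic is a product of linear forms. Therefore the map which sends $(y,y')\in\g_1\oplus\g_1$ to the binary quartic $h(sy+ty)$ is surjective. Its five coefficients are the remaining invariants. Thus $e\ge7$, contrary to (\ref{eq:count}).
\end{proof}

\subsection{The spectra of the simple singularities}

\begin{proof}[Proof of Corollary \ref{th:spec}]
Every nonempty $J$ with $J=J^*$ is of the form $J(X)$, so for $R$ we only need to list the values in Theorem \ref{th:time}. The value $0$ comes from $J=I$, and type $E$ is immediate.

In type $A_n$ we have $\lfloor (n-1)/(2p)\rfloor=\lfloor d/p\rfloor$. For $1\le p\le d$, this value is attained by $J=\{p,n+1-p\}$. If $d=0$, then $J=I$ is the only choice.

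In type $D_n$, the value $\lfloor d/p\rfloor$ is attained by $J=\{p\}$ for $1\le p\le d$. The cases $J=\{n-1\}$ and $J=\{n\}$ occur only when $d$ is even, and then $2$ is already on the list.

Now suppose that $k$ does not have characteristic $2$. A simple hypersurface singularity of positive dimension is defined by a series $g(x,y)+z_1^2+\dots+z_r^2$, where $r\ge0$ and $g+z_1^2$ defines a rational double point. So it suffices to show that the hypersurfaces defined by $f$ and by $f+z^2$ have the same Orlov spectrum.

Kn\"orrer \cite{Kn} (see also \cite[Ch.~12]{Y}) constructed exact functors $\Phi$ and $\Psi$ in opposite directions between their stable categories, such that
\begin{equation*}
\Psi\Phi X\cong X\oplus X[1],\qquad \Phi\Psi Y\cong Y\oplus Y[1].
\end{equation*}
If $\Psi Y$ is a summand of an object built from $m$ objects of $\langle X\rangle$, then $Y$ is a summand of an object built from $m$ objects of $\langle\Phi X\rangle$. Thus $\Phi$ does not increase generation time, and in the same way neither does $\Psi$. Since $\langle\Psi\Phi X\rangle=\langle X\rangle$ and $\langle\Phi\Psi Y\rangle=\langle Y\rangle$, both functors preserve it.
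\end{proof}

\end{document}
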